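\documentclass{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\title{The free photon limit of compact $U(1)$ lattice gauge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the scaling limit of the field strength in compact $U(1)$ lattice gauge theory on $\Z^d$, $d\ge4$, at every fixed value of the coupling. The limit is a multiple of the free Maxwell field plus an independent white noise. Finite-dimensional distributions converge in total variation, and the plaquette two-point function is given to leading order by the same multiple of the photon propagator. The result covers the Wilson and Villain actions. For both, we show that the multiple is monotone in the coupling, zero at strong coupling and positive at weak coupling. Convergence at fixed coupling was previously known for exact test forms, on which the Maxwell field cannot be distinguished from white noise. The proof is a martingale approximation, in which reflection positivity takes the place of a small parameter; a comparison of operators in the manner of Stein's method then gives total variation.
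\end{abstract}

\section{Introduction}

Compact $U(1)$ gauge theory, introduced by Wilson \cite{Wilson}, is the basic lattice model of electromagnetism. Each edge $e$ of $\Z^d$ carries an angle $\theta_e$, each plaquette $p$ carries the circulation $\dd\theta_p$, and a configuration has weight $\exp(\beta\sum_p\cos \dd\theta_p)$. Expanding the cosine suggests that, seen from far away, the field strength is the \emph{free Maxwell field}. This is the centred Gaussian $2$-form whose variance on a test form $f$ is $\|Pf\|^2$, where $P$ is the projection onto exact forms. The expansion ignores the periodicity of the angles, which allows magnetic monopoles, and in three dimensions these confine at every coupling \cite{GM}. For $d\ge4$ it has long been expected that there is a \emph{Coulomb phase}, throughout which the monopoles only renormalise the charge and the theory scales to free photons.

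The existence of a deconfined phase in $d=4$ was proved by Guth \cite{Guth} and by Fr\"ohlich and Spencer \cite{FS}. The latter also showed that, for the Villain action at large $\beta$, plaquette correlations are not summable. The contribution of monopoles to Wilson loops is quantified in \cite{GS}. As for scaling limits, Gross \cite{Gross} treated $d=3$ with $\beta$ tending to infinity along with the scale. The closest result to ours is that of Driver \cite{Driver}, who obtained a Gaussian limit in $d=4$ at fixed $\beta$ on the \emph{current sector}, that is, for exact test forms. On such forms the Maxwell field and white noise have the same law, and Driver's limit holds in the confining phase as well. It therefore leaves the photon undetected.

More is known for scalar fields. Dario and Wu \cite{DW} found the two-point asymptotics of the low temperature Villain spin model in $d\ge3$, and they anticipate that their perturbative method extends to abelian gauge theory. Several planar height functions have recently been shown to converge to the Gaussian free field outside perturbative regimes \cite{DKLM,OA1,OA2}; the proof in \cite{OA2} rests on reflection positivity and a spectral sum rule. Rotational invariance of scalar two-point functions is studied through the mirrors of the cubic lattice in \cite{Qiu}. We are not aware of a proof of the Maxwell limit for the full field strength, or of the asymptotics of the plaquette correlation, at any fixed coupling in the Coulomb phase. This is the problem considered here.

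\medskip
\noindent\textbf{Question:} \emph{Fix $d\ge4$ and $\beta>0$. Does the field strength, averaged at scale $L$ against arbitrary test forms, have a Gaussian limit as $L\to\infty$, and is the nonlocal part of this limit the Maxwell field?}
\medskip

We answer both parts affirmatively, for every $\beta$, in the infinite-volume state with free boundary conditions. The two standard actions illustrate the outcome.

\begin{example}[Wilson action]
Let $d=4$. In Section \ref{sec:wilson} we obtain $\beta_c\in(0,\infty)$ and a nondecreasing function $\kappa(\beta)$, zero for $\beta<\beta_c$ and positive for $\beta>\beta_c$, with the following properties. For every $\beta>0$ and every nonzero test form $f$, with discretisation $f_L$ as in \eqref{eq:fL},
\[
\beta\sum_p f_{L,p}\sin\dd\theta_p\ \longrightarrow\ \mathcal N\Big(0,\ \kappa\|Pf\|^2+\big(\beta\,\E[\cos\dd\theta_p]-\kappa\big)\|f\|^2\Big)
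\]
in total variation. Moreover, for two plaquettes parallel to the $(1,2)$-plane,
\[
\E\big[\sin\dd\theta_{12}(0)\,\sin\dd\theta_{12}(x)\big]=\frac{\kappa}{\pi^2\beta^2}\,\frac{x_3^2+x_4^2-x_1^2-x_2^2}{|x|^6}+o(|x|^{-4}).
\]
\end{example}

\begin{example}[Villain action]
For the Villain action in $d=4$, the dual model is a closed integer-valued $2$-form with Gaussian weight $\exp(-\|\cdot\|^2/2\beta)$. For every $\beta$ it converges to $\sqrt{\kappa(\beta)}$ times the Maxwell field, with no white noise. Section \ref{sec:villain} shows that $\kappa$ again has a nontrivial threshold, and that $\beta-\kappa(\beta)$ is exponentially small for large $\beta$.
\end{example}

The general statement is Theorem \ref{thm:main}. We identify the Coulomb phase with the set where the helicity modulus $\kappa$ is positive; see \cite{Cardy} for this order parameter. We do not prove that $\beta_c$ coincides with the threshold for the area law, we do not decide whether $\kappa(\beta_c)>0$, and we do not treat macroscopic Wilson loops.

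To pass from convergence in law to total variation, we adapt the comparison of operators used by Fischer, Gaunt, Reinert and Swan \cite{FGRS} for posterior distributions. They subtract the Gaussian Stein operator from that of the law under study and expand the difference to third order. The result is controlled in total variation because the gradient of the solution of the Stein equation lies in a fixed Euclidean ball. Our proof makes two comparisons. The first, a form of the martingale central limit theorem, sets the evolution of the dual field along one lattice axis against the heat operator. It produces three terms, which measure (i) the distance of the drift from a linear one, (ii) the distance of the quadratic variation from a constant, and (iii) the size of the increments. The second sets the Langevin--Stein operator of the gauge field against the Gaussian one, and uses the gradient estimate of \cite{FGRS} to reach total variation.

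For a posterior, such terms are small because the log-likelihood is nearly quadratic. Here the action is far from quadratic, and the smallness has to come from reflection positivity. Positivity in the diagonal mirrors localises the quadratic variation, which settles (ii). Together with conservation of flux it also forces the limiting covariance to be that of the Maxwell field. Reversibility then expresses (i) through two-point functions alone. This last step is modelled on the martingale approximation of Kipnis and Varadhan \cite{KV}, and on the principle that a quantum field with a free two-point function is free \cite{Pohl}.

\medskip
Section \ref{sec:main} gives the setting, the two comparison lemmas, and the main theorem with its proof. Section \ref{sec:appl} treats the Villain and Wilson actions. The construction of the state is in Appendix \ref{app:state}, and the estimates drawn from reflection positivity are in Appendix \ref{app:rp}.

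\section{Main results}\label{sec:main}

\subsection{Notations}

Throughout, $d\ge4$. Let $\W=\bigwedge^2\R^d$, with orthonormal basis $e_i\wedge e_j$, $i<j$, and let $\iota_\xi$ be the adjoint of $\xi\wedge\cdot\,$. We identify a lattice $2$-form with a map $f:\Z^d\to\W$, where $f_{ij}(x)$ is the value on the plaquette with centre $x+(e_i+e_j)/2$. Sums and products over plaquettes count each of them once. We write $\dd$ and $\dd^*$ for the exterior derivative and its adjoint, on the lattice or in the continuum, and $\tau_x$ for translation by $x$ of a form or an observable. The symbol $\|\cdot\|$ denotes a Euclidean, $\ell^2$ or $L^2(\R^d)$ norm, while $\|X\|_r=(\E|X|^r)^{1/r}$ for a random variable $X$.

On $\mathsf H=L^2(\R^d;\W)$, let $P$ be the Fourier multiplier $P(\xi)=|\xi|^{-2}\,\xi\wedge\iota_\xi$, and let $P^\perp=I-P$. Away from the origin, $P$ has the kernel
\[
\mathcal M_{ij,kl}=\delta_{jl}m_{ik}-\delta_{jk}m_{il}-\delta_{il}m_{jk}+\delta_{ik}m_{jl},\qquad m_{ik}(x)=\frac{\delta_{ik}|x|^2-d\,x_ix_k}{|\mathbb S^{d-1}|\,|x|^{d+2}}.
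\]
We discretise $f\in\mathsf H$ at scale $L$ by
\begin{equation}\label{eq:fL}
f_L(x)=L^{d/2}\int_{(x+[0,1)^d)/L}f(y)\,dy,\qquad x\in\Z^d.
\end{equation}
Then $\|f_L\|\le\|f\|$, and $\sup_x\|f_L(x)\|\to0$ as $L\to\infty$.

The following fact is used several times: a bilinear or sesquilinear form on $\bigwedge^2\R^m$, or on its complexification, which is invariant under signed permutations is a multiple of the inner product. Indeed, sign changes remove the off-diagonal entries and permutations equalise the diagonal ones.

Finally, $N$ is a standard normal vector, and $d_{\rm TV}$ and $d_{\rm Wass}$ are the total variation and $1$-Wasserstein distances. Constants $C$ may depend on $d$, on the action and on fixed test forms, but never on the scale or the volume.

\subsection{Setup}

An \emph{action} is a function $V:\R/2\pi\Z\to\R$, and we write $e^{-V(s)}=\sum_{k\in\Z}w(k)e^{iks}$. Given a finite set $\Lambda$ of plaquettes, the angles on the edges of these plaquettes have density proportional to $e^{-\mathcal S}$, where $\mathcal S=\sum_{p\in\Lambda}V(\dd\theta_p)$. The \emph{field strength} is
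\[
F_p=V'(\dd\theta_p).
\]
For two sequences $w,\tilde w$, we write $w\succeq\tilde w$ if the matrix $w(\frac{u+v}2)\tilde w(\frac{u-v}2)$, $u,v\in\Z$, set to zero when $u+v$ is odd, is positive semidefinite. In terms of the corresponding actions, this says that $e^{-V(s-t)-\tilde V(s+t)}$ is a positive semidefinite kernel on the circle.

\medskip
\noindent\textbf{Assumption A.}
\begin{enumerate}
\item $V$ is even and real analytic, and $w(k)>0$ for all $k$.
\item $w\succeq w$.
\end{enumerate}

\begin{remark}\label{rk:actions}
The Wilson action $V=-\beta\cos$ has $w_\beta(k)=I_k(\beta)$, the modified Bessel function. The Villain action has $w_\beta(k)=e^{-k^2/2\beta}$. In both cases $w_\beta\succeq w_{\beta'}$ for $\beta\ge\beta'>0$, so Assumption A holds. For the first, the kernel is $\exp\{(\beta+\beta')\cos s\cos t+(\beta-\beta')\sin s\sin t\}$. For the second, use \eqref{eq:gaussker} below.
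\end{remark}

The dual variable is the \emph{flux} $n$. It takes values in the lattice $\mathcal L_\Lambda$ of integer $2$-forms supported in $\Lambda$ with $\dd^*n=0$, and it has weight $\prod_{p\in\Lambda}w(n_p)$. We use $\E_\Lambda$ for both models. Expanding in Fourier series gives, for $f$ supported in $\Lambda$,
\begin{equation}\label{eq:dual}
\E_\Lambda\big[e^{i\ip nf}\big]=\E_\Lambda\Big[\exp\sum_p\big\{V(\dd\theta_p)-V(\dd\theta_p+f_p)\big\}\Big].
\end{equation}

We need Ginibre's duplication argument \cite{Gin} in the following form; for Gaussian weights see also \cite{FP,RS}.

\begin{lemma}[Comparison of weights]\label{lem:gin}
Let $W,\tilde W$ be probability weights with finite second moments on a Euclidean lattice $\mathcal L$. Suppose that $W(\frac{u+v}2)\tilde W(\frac{u-v}2)$ is positive semidefinite on each coset of $2\mathcal L$. Then, for all $f$,
\[
\E_W[\cos\ip nf]\le\E_{\tilde W}[\cos\ip nf],\qquad \E_W[\ip nf^2]\ge\E_{\tilde W}[\ip nf^2].
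\]
\end{lemma}

\begin{proof}
The map $(n,\tilde n)\mapsto(u,v)=(n+\tilde n,n-\tilde n)$ is a bijection from $\mathcal L^2$ onto the pairs lying in a common coset of $2\mathcal L$. Now sum the identities $\cos\ip{\tilde n}f-\cos\ip nf=2\sin\frac{\ip uf}2\sin\frac{\ip vf}2$ and $\ip nf^2-\ip{\tilde n}f^2=\ip uf\ip vf$ against $W(n)\tilde W(\tilde n)$.
\end{proof}

By the Schur product theorem, the hypothesis holds for product weights on $\mathcal L_\Lambda$ with $w_p\succeq\tilde w_p$ for all $p$. It also holds for $W\propto e^{-\ip n{An}}$ and $\tilde W\propto e^{-\ip n{\tilde An}}$ with $\tilde A\ge A>0$, because the kernel is then proportional to
\begin{equation}\label{eq:gaussker}
e^{-\ip u{(A+\tilde A)u}/4}\;e^{\ip u{(\tilde A-A)v}/2}\;e^{-\ip v{(A+\tilde A)v}/4}.
\end{equation}

A \emph{mirror} is a hyperplane $\{x_i=s\}$ with $s\in\frac12\Z$, or $\{x_i\pm x_j=s\}$ with $s\in\Z$. The reflection $\vartheta$ in a mirror acts on forms. We set $\Theta n=-\vartheta n$, and $\Theta G=G\circ\Theta$ for observables. An observable is \emph{on one side} of a hyperplane if it depends only on plaquettes whose centres lie strictly on that side. The next proposition, proved in Appendix \ref{app:state}, collects properties of a classical kind \cite{FILS,Gin,OS}.

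\begin{proposition}[The infinite-volume state]\label{prop:state}
Under Assumption A the following hold.
\begin{enumerate}
\item[(a)] As $\Lambda$ exhausts the plaquettes of $\Z^d$, the laws of $n$ and of $\dd\theta$ converge. The limits, both denoted $\PP$, are mixing, and are invariant under lattice isometries and under a global change of sign.
\item[(b)] There is a constant $K$ such that $\|\ip nf\|_4\le K\|f\|$ for all $f$, in every $\Lambda$ and in the limit.
\item[(c)] $\E[\overline{\Theta G}\,G]\ge0$ for every square-integrable $G(n)$ on one side of a mirror.
\item[(d)] As $\Lambda$ exhausts the cylinder $\Z\times[-R,R]^{d-1}$, the law of $n$ converges to a law $\PP^R$, and $\PP^R\to\PP$ as $R\to\infty$. The law $\PP^R$ is invariant under $\tau_{e_1}$, and under $\Theta$ for each mirror $\{x_1=s\}$ with $s\in\Z+\frac12$. If $G,G'$ are square-integrable and on the side $\{x_1>s\}$, and $\mathcal F$ is generated by the remaining plaquettes, then
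\begin{equation}\label{eq:markov}
\E^R\big[\E^R[G\,|\,\mathcal F]\,G'\big]=\E^R[\Theta G\;G'].
\end{equation}
\end{enumerate}
\end{proposition}

We write $n_L(f)=\ip n{f_L}$, which by (b) is defined for all $f\in\mathsf H$, and $F_L(f)=\ip F{f_L}$ for compactly supported $f\in\mathsf H$.

\subsection{Stein's method of comparison of operators}\label{sec:stein}

We call an integrable random vector $\rho$ a \emph{score} for $X\in\R^r$ if $\E[\nabla G(X)]=-\E[\rho\,G(X)]$ for all smooth $G$ that are bounded together with their gradient. In that case $\mathcal T_Xu=\Delta u(X)+\ip\rho{\nabla u(X)}$ has mean zero for smooth $u$ with bounded derivatives. The Gaussian counterpart is $\mathcal T_Nu(x)=\Delta u(x)-\ip x{\nabla u(x)}$. Our first lemma is the argument of \cite[Section 2.3]{FGRS}, stopped at an intermediate time.

\begin{lemma}[Total variation bound]\label{lem:tv}
If $X$ is integrable and has a score $\rho$, then for $0<t<1$,
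\[
d_{\rm TV}(X,N)\le\sqrt{\pi t/2}\;\E\|\rho+X\|+\sqrt{(1-t)/t}\;d_{\rm Wass}(X,N).
\]
\end{lemma}

\begin{proof}
It suffices to test against continuous $\phi:\R^r\to[0,1]$. Put $\phi_s(x)=\E[\phi(\sqrt sN+\sqrt{1-s}\,x)]$. Gaussian integration by parts, in each unit direction, gives $\|\nabla\phi_s\|\le\sqrt{2/\pi}\sqrt{(1-s)/s}$. The function $u=\int_\epsilon^t\frac{\phi_s}{2(1-s)}\,ds$ solves $\mathcal T_Nu=\phi_t-\phi_\epsilon$, and $\|\nabla u\|\le\sqrt{2/\pi}\arcsin\sqrt t\le\sqrt{\pi t/2}$. Subtracting $\E[\mathcal T_Xu]=0$, we get
\[
|\E[\phi_t(X)-\phi_\epsilon(X)]|=|\E\ip{\rho+X}{\nabla u(X)}|\le\sqrt{\pi t/2}\;\E\|\rho+X\|.
\]
Let $\epsilon\to0$. Then use the Lipschitz bound on $\phi_t$ and $\E[\phi_t(N)]=\E[\phi(N)]$.
\end{proof}

The second lemma compares a discrete evolution with the heat operator. It is a form of the martingale central limit theorem \cite{McL}.

\begin{lemma}[Third order bound]\label{lem:third}
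Let $M=\sum_k\tilde D_k$ be a finite sum of martingale differences, let $X$ be a real random variable, and let $\sigma\ge0$. Set
\[
\mathfrak D_1=\E|X-M|,\qquad\mathfrak D_2=\E\Big|\sum_k\tilde D_k^2-\sigma^2\Big|,\qquad\mathfrak D_3=\sum_k\E|\tilde D_k|^3.
\]
Then $|\E[e^{iX}]-e^{-\sigma^2/2}|\le C_\sigma(\mathfrak D_1+\mathfrak D_2+\mathfrak D_3)$, where $C_\sigma$ depends only on $\sigma$.
\end{lemma}

\begin{proof}
For $v\ge0$ let $u(v,x)=\chi(v)e^{ix+v/2}$, where $\chi$ is smooth, compactly supported and equal to $1$ on $[0,\sigma^2+1]$. For all real $y$,
\[
\big|u(v+y^2,x+y)-u(v,x)-y\,\partial_xu-y^2(\partial_v+\tfrac12\partial_x^2)u\big|\le C_\sigma|y|^3.
\]
Apply this along the partial sums of $(\tilde D_k^2,\tilde D_k)$, and write $S=\sum_k\tilde D_k^2$. The first order terms have mean zero. Since $(\partial_v+\frac12\partial_x^2)u$ is bounded and vanishes for $v\le\sigma^2+1$, the second order terms add up to at most $C_\sigma(S-\sigma^2-1)_+$. Hence $|\E[u(S,M)]-1|\le C_\sigma(\mathfrak D_2+\mathfrak D_3)$. As $u$ is Lipschitz, replacing $(S,M)$ by $(\sigma^2,X)$ costs $C_\sigma(\mathfrak D_1+\mathfrak D_2)$.
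\end{proof}

\subsection{Back to the gauge field}\label{sec:back}

We regard the first coordinate as time and write $x=(t,y)$. Let $\W_0$ be the span of the $e_i\wedge e_j$ with $2\le i<j$, and let $\mathsf H_0=L^2(\R^d;\W_0)$. For a block length $b$ and a finitely supported $\psi:\Z^{d-1}\to\W_0$, define
\begin{equation}\label{eq:Dk}
D_k(\psi)=\sum_{t=kb}^{(k+1)b-1}\sum_y\ip{n(t,y)}{\psi(y)},\qquad k\in\Z.
\end{equation}
A number is \emph{dyadic} if it belongs to $2^{\Z}$. A \emph{spatial step form} is a compactly supported $g\in\mathsf H_0$ which is constant on the cubes of a grid $\eta\Z^d$, with $\eta$ dyadic. If $b$ and $L$ are dyadic and $\eta L\ge b$, then $g_L(t,\cdot)$ is constant on each block. We then set $D_k[g]=D_k(g_L(kb,\cdot))$, so that $n_L(g)=\sum_kD_k[g]$.

The next two propositions are proved in Appendix \ref{app:rp}.

\begin{proposition}[Quadratic variation]\label{prop:qv}
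There are numbers $\kappa_1\ge\kappa_2\ge\kappa_4\ge\dots\ge0$ such that, for every dyadic $b\ge1$ and every spatial step form $g$,
\[
\sum_kD_k[g]^2\to\kappa_b\|g\|^2\quad\text{in }L^2(\PP),\text{ as }L\to\infty\text{ through dyadic values}.
\]
\end{proposition}

We define $\kappa=\lim_{b\to\infty}\kappa_b$.

\begin{proposition}[Covariance]\label{prop:cov}
For every $f\in\mathsf H$ we have $\E[n_L(f)^2]\to\kappa\|P^\perp f\|^2$ as $L\to\infty$. Moreover, $\E[n_{ij}(0)n_{kl}(x)]=-\kappa\mathcal M_{ij,kl}(x)+o(|x|^{-d})$ as $|x|\to\infty$.
\end{proposition}

Because the same constant appears in both propositions, the drift is asymptotically linear, as we now show. Write $\xi=(\xi_1,\xi')$ and $\omega=|\xi'|$, and let $P'$ be the analogue of $P$ in the $d-1$ spatial variables. The compression of $P^\perp$ to $\mathsf H_0$ is the multiplier $\Pi=I-\omega^2|\xi|^{-2}P'$. Define an operator on $\mathsf H_0$ by
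\[
(\mathcal Uf)(t)=f(t)-\int_t^\infty\omega e^{-\omega(s-t)}P'f(s)\,ds.
\]
Its multiplier is $I-zP'$ with $z=\omega/(\omega-i\xi_1)$. Since $|z|^2=\operatorname{Re}z=\omega^2/|\xi|^2$,
\begin{equation}\label{eq:U}
\mathcal U^*\mathcal U=\Pi,\qquad\mathcal U+\mathcal U^*=2\Pi.
\end{equation}

Fix spatial step forms $f,g$ and a dyadic $b\ge1$. Let $\mathcal F_k$ be generated by the plaquettes with centre in $\{x_1\le kb-\frac12\}$. Under $\PP^R$, set
\[
X=n_L(f),\qquad\tilde D_k=D_k[g]-\E^R[D_k[g]\,|\,\mathcal F_k],\qquad M=\sum_k\tilde D_k,\qquad\sigma^2=\kappa\|\mathcal Uf\|^2=\kappa\|P^\perp f\|^2.
\]
By Proposition \ref{prop:state}(b) and (d), expectations of local functions of $n$ of at most quadratic growth converge as $R\to\infty$. We choose $R=R(L)$ so large that the finitely many such expectations used below, including $\E^R[e^{iX}]$, are within $1/L$ of their values under $\PP$.

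\begin{lemma}[The three terms]\label{lem:terms}
As $L\to\infty$ through dyadic values, $\mathfrak D_3\to0$ and
\begin{align*}
\limsup\mathfrak D_1^2&\le\kappa\|g-\mathcal Uf\|^2+(\kappa_b-\kappa)\|g\|^2,\\
\limsup\mathfrak D_2&\le\big|\kappa_b\|g\|^2-\sigma^2\big|+2\sqrt{\kappa_b(\kappa_b-\kappa_{2b})}\,\|g\|^2.
\end{align*}
\end{lemma}

\begin{proof}
There are $O(L/b)$ nonzero increments, each of $L^4$ norm $O(\sqrt{b/L})$. Hence $\mathfrak D_3\to0$.

For two profiles $\psi,\psi'$ put $\gamma_j=\E^R[D_0(\psi)D_j(\psi')]$. For the mirror $\{x_1=-\frac12\}$ we have $\Theta D_j=-D_{-1-j}$. Thus $\gamma_{-j}=\gamma_j$, and \eqref{eq:markov} gives
\begin{equation}\label{eq:drift}
\E^R\big[\E^R[D_0(\psi)\,|\,\mathcal F_0]\,D_j(\psi')\big]=-\gamma_{j+1},\qquad j\ge0.
\end{equation}
Take $j=0$ and $\psi'=\psi$. The conditional mean of $D_0(\psi)$ then has second moment $-\gamma_1=\E^R[D_0^2]-\frac12\E^R[(D_0+D_1)^2]$. Proposition \ref{prop:qv}, used for $b$ and for $2b$, yields
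\[
\sum_k\E^R[(D_k[g]-\tilde D_k)^2]\to(\kappa_b-\kappa_{2b})\|g\|^2.
\]
The bound on $\mathfrak D_2$ follows from the Cauchy--Schwarz inequality and Proposition \ref{prop:qv}.

For $\mathfrak D_1$, we know that $\E^R[X^2]\to\kappa\|\mathcal Uf\|^2$ and $\limsup\E^R[M^2]\le\kappa_b\|g\|^2$. It remains to prove that
\begin{equation}\label{eq:MX}
\E^R[MX]\to\kappa\ip g{\mathcal Uf}.
\end{equation}
By bilinearity we may assume that $f$ and $g$ are each supported in one time slab of a common grid $\eta\Z^d$. A slab consists of $m=\eta L/b$ blocks. Let $\psi,\psi'$ be the profiles of $g_L,f_L$. By \eqref{eq:drift}, for blocks $k$ and $l$ in the respective slabs, $\E^R[\tilde D_kD_l[f]]$ equals $\gamma_{l-k}+\gamma_{l-k+1}$ if $l\ge k$, and $0$ otherwise. There are three cases.
\begin{itemize}
\item If the slab of $f$ precedes that of $g$, both sides of \eqref{eq:MX} vanish.
\item If it follows that of $g$, then $\E^R[MX]=\E^R[n_L(g)(X+\tau_{be_1}X)]$, and $\|\tau_{be_1}X-X\|_2=O(\sqrt{b/L})$. The limit is $2\kappa\ip g{\Pi f}$ by Proposition \ref{prop:cov}. This equals $\kappa\ip g{\mathcal Uf}$ by \eqref{eq:U}, because $\ip{\mathcal Ug}f=0$.
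\item If the slabs coincide, then
\[
\E^R[MX]=\sum_{j=0}^{m-1}(m-j)(\gamma_j+\gamma_{j+1})=\E^R[n_L(g)X]+\sum_{j=1}^m\gamma_j.
\]
The last sum is $O(\sqrt{b/L})$ by Cauchy--Schwarz, so the limit is $\kappa\ip g{\Pi f}$. Reversing time about the middle of the slab fixes $f$ and $g$ and exchanges $\mathcal U$ with $\mathcal U^*$. Hence $\ip g{\Pi f}=\ip g{\mathcal Uf}$ by \eqref{eq:U}.\qedhere
\end{itemize}
\end{proof}

We can now state and prove the main result.

\begin{theorem}[Free photon limit]\label{thm:main}
Let $d\ge4$, let $V$ satisfy Assumption A, and put $\mathcal I=\E[V''(\dd\theta_p)]$. Then $0\le\kappa<\mathcal I$, and the following hold.
\begin{enumerate}
\item[(i)] For every $f\in\mathsf H$, $n_L(f)$ converges in law to $\mathcal N(0,\kappa\|P^\perp f\|^2)$ as $L\to\infty$.
\item[(ii)] For linearly independent, compactly supported $f_1,\dots,f_r\in\mathsf H$,
\[
d_{\rm TV}\big((F_L(f_i))_{i\le r},\ \mathcal N(0,\Sigma)\big)\to0,\qquad\Sigma_{ij}=\kappa\ip{f_i}{Pf_j}+(\mathcal I-\kappa)\ip{f_i}{f_j}.
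\]
\item[(iii)] $\E[F_{ij}(0)F_{kl}(x)]=\kappa\,\mathcal M_{ij,kl}(x)+o(|x|^{-d})$ as $|x|\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The flux.} Combine Lemmas \ref{lem:third} and \ref{lem:terms}, let $b\to\infty$, and then let $g\to\mathcal Uf$ in $\mathsf H_0$. This proves (i) for spatial step forms and dyadic $L$.

The space $P^\perp\mathsf H_0$ is dense in $P^\perp\mathsf H$. Indeed, a form in the orthogonal complement is $e_1\wedge u$ with $u$ spatial and $\iota_\xi(e_1\wedge\hat u)=0$, which forces $\xi_1\hat u=0$. Proposition \ref{prop:cov} therefore extends (i) to all $f\in\mathsf H$.

For general scales, note that
\begin{equation}\label{eq:scale}
n_{cL}(f)=n_L(f^c),\qquad f^c=c^{-d/2}f(\cdot/c).
\end{equation}
The family $\{f^c:1\le c\le2\}$ is compact, $\|P^\perp f^c\|=\|P^\perp f\|$, and $f\mapsto\E[e^{in_L(f)}]$ is $K$-Lipschitz. So (i) holds without restriction on $L$.

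\emph{The field strength, in law.} Let $f$ be compactly supported. A third order Taylor expansion gives
\[
\sum_p\{V(\dd\theta_p+f_{L,p})-V(\dd\theta_p)\}=F_L(f)+Y_L,\qquad Y_L=\frac12\sum_pV''(\dd\theta_p)f_{L,p}^2+O\big(\|f\|^2\sup_p|f_{L,p}|\big).
\]
The variables $Y_L$ are uniformly bounded. They converge in probability to $\mathcal I\|f\|^2/2$, by the ergodic theorem when $f$ is constant on the cubes of a grid, and by approximation in general. By \eqref{eq:dual}, $\E[e^{-F_L(f)-Y_L}]=\E[e^{in_L(f)}]$. Applied to $2f$, this shows that $e^{-F_L(f)}$ is bounded in $L^2$. Hence (i) gives
\[
\E[e^{-F_L(f)}]\to\exp\big\{\tfrac12\mathcal I\|f\|^2-\tfrac12\kappa\|P^\perp f\|^2\big\}.
\]
So $X=(F_L(f_i))_{i\le r}$ converges to $\mathcal N(0,\Sigma)$ in law and with all moments.

\emph{Total variation.} Let $\mathcal TG=\Delta G-\ip{\nabla\mathcal S}{\nabla G}$ be the Langevin--Stein operator of the gauge field, with derivatives taken in the angles. For smooth local functions of $\dd\theta$, integration by parts in finite volume gives, in the limit,
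\[
\E\ip{\nabla G}{\nabla G'}=-\E[G'\,\mathcal TG],\qquad\E[(\mathcal TG)^2]=\E\|\nabla^2G\|_{\rm HS}^2+\E\ip{\nabla G}{\nabla^2\mathcal S\,\nabla G}.
\]
Each edge lies in $2(d-1)$ plaquettes. Hence $\nabla^2\mathcal S$ is bounded in operator norm, and $\|\nabla F_L(f)\|$ and $\|\nabla^2F_L(f)\|_{\rm HS}$ are at most $C\|f\|$. It follows that $\|\mathcal TF_L(f)\|_2\le C\|f\|$.

We have $\nabla F_L(f)=\dd^*(V''(\dd\theta)f_L)$. As for $Y_L$, the ergodic theorem shows that $\|\nabla F_L(f)\|^2$ converges in probability to the integral of a quadratic form in $f(x)$. By lattice symmetry the limit is $\mu\|f\|^2$. Evaluating the form at $e_1\wedge e_2$ gives $\mu=2\E[(V''(\dd\theta_p)-V''(\dd\theta_{p'}))^2]$, with $p,p'$ adjacent and coplanar. Condition on all angles except those on one edge of $p$ and one edge of $p'$, neither of them shared. This shows that $(\dd\theta_p,\dd\theta_{p'})$ has a density bounded below, uniformly in $\Lambda$. Since $V''$ is not constant, $\mu>0$. Now
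\[
\mu\|f\|^2=-\lim\E[F_L(f)\,\mathcal TF_L(f)]\le C\|f\|\lim\|F_L(f)\|_2,
\]
and choosing $f\ne0$ with $Pf=0$ proves $\kappa<\mathcal I$.

We may thus replace the $f_i$ by linear combinations for which $\Sigma=I$. The matrix $\Gamma_{ij}=\ip{\nabla X_i}{\nabla X_j}$ has bounded gradient and converges in probability to an invertible matrix $\Gamma_\infty$. Let $\chi$ be a smooth $[0,1]$-valued function, compactly supported in the invertible matrices, with $\chi(\Gamma_\infty)=1$. Put $A=\chi(\Gamma)\Gamma^{-1}$. Then $\chi(\Gamma)(\partial_iG)(X)=\sum_jA_{ij}\ip{\nabla X_j}{\nabla(G(X))}$, so that
\[
\E[\chi(\Gamma)(\partial_iG)(X)]=-\E[G(X)Z_i],\qquad Z_i=\sum_j\big(A_{ij}\mathcal TX_j+\ip{\nabla X_j}{\nabla A_{ij}}\big).
\]
Here $\E\|Z\|\le C$. Also $Z=0$ where $\chi(\Gamma)=0$, because the gradient of a nonnegative function vanishes at its zeros. Let $\tilde\PP$ have density proportional to $\chi(\Gamma)$ with respect to $\PP$. Then $d_{\rm TV}(\tilde\PP,\PP)\to0$. Under $\tilde\PP$ the vector $X$ has the score $Z/\chi(\Gamma)$, which is bounded in $L^1$, and $d_{\rm Wass}(X,N)\to0$. Lemma \ref{lem:tv} gives $\limsup d_{\rm TV}(X,N)\le C\sqrt t$ for every $t\in(0,1)$, which proves (ii).

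\emph{Correlations.} Differentiating \eqref{eq:dual} gives $\E[F_pF_{p'}]=-\E[n_pn_{p'}]$ for distinct plaquettes $p,p'$. So (iii) follows from Proposition \ref{prop:cov}.
\end{proof}

\begin{remark}
On exact forms the variance in (ii) is $\mathcal I\|f\|^2$, which does not involve $\kappa$; this is the sector treated in \cite{Driver}. The white noise in (ii) is a contact term, and it is invisible in (iii). For $d=4$ the Hodge star exchanges $P$ and $P^\perp$, so (i) says that the closed form $*n$ converges to $\sqrt\kappa$ times the Maxwell field.
\end{remark}

\begin{remark}
The right-hand side of \eqref{eq:dual} is the ratio of the partition functions with and without an external field. By (i), the free energy cost of $f_L$ tends to $\frac\kappa2\ip{\dd f}{(-\Delta)^{-1}\dd f}$. This is Coulomb's law for the smeared magnetic current $\dd f$, and it identifies $\kappa$ as the helicity modulus.
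\end{remark}

\section{Applications}\label{sec:appl}

By Remark \ref{rk:actions}, Theorem \ref{thm:main} applies to the Villain and Wilson actions for every $\beta>0$. It remains to decide when $\kappa>0$. For two actions satisfying Assumption A, Lemma \ref{lem:gin} and Proposition \ref{prop:cov} give
\begin{equation}\label{eq:mono}
w\succeq\tilde w\quad\Longrightarrow\quad\kappa(w)\ge\kappa(\tilde w).
\end{equation}
In particular $\kappa(\beta)$ is nondecreasing for both actions. In this section constants do not depend on $\beta$, and $|q|_1$ is the $\ell^1$ norm of a form $q$.

\subsection{Villain action}\label{sec:villain}

\begin{proposition}\label{prop:villain}
For the Villain action, $\kappa(\beta)=0$ for small $\beta$, and for large $\beta$,
\[
\beta-C\beta^2e^{-\pi^2\beta/(2d)}\le\kappa(\beta)\le\beta.
\]
\end{proposition}

\begin{proof}
\emph{Small $\beta$.} We use only that $w(k)\le\epsilon^{|k|}w(0)$ with $\epsilon$ small. Split $n$ into connected components, two plaquettes being adjacent when they share an edge. Each component satisfies the constraint on its own. Reversing its sign preserves the weight, and deleting it shows that a given form $q$ is a component with probability at most $\epsilon^{|q|_1}$. Therefore
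\begin{equation}\label{eq:cluster}
\E_\Lambda[\ip n{f_L}^2]\le\sum_{q\text{ connected}}\epsilon^{|q|_1}\ip q{f_L}^2.
\end{equation}
Let $f$ be smooth and compactly supported. At most $L^dC^k$ connected forms with $|q|_1=k$ meet the support of $f_L$. Constant forms are exact, so $\sum_xq(x)=0$, and hence $|\ip q{f_L}|\le Ck^2L^{-1-d/2}$. The right-hand side of \eqref{eq:cluster} is thus $O(L^{-2})$, and $\kappa=0$.

\emph{Large $\beta$.} We pass to the monopole gas, as in \cite{FS,Guth}. Let $\Lambda$ consist of the plaquettes of a large box. Fix a smooth compactly supported $3$-form $\zeta$ with $\dd^*\zeta\ne0$. Put $\zeta^L(x)=L^{1-d/2}\zeta(x/L)$ and $f=\dd^*\zeta^L$, so that $\|f-(\dd^*\zeta)_L\|\to0$. Poisson summation in the span of $\mathcal L_\Lambda$ gives
\begin{equation}\label{eq:poisson}
\E_\Lambda[\ip nf^2]=\beta\|f\|^2-4\pi^2\beta^2\,\E^*[\ip{\dd y}{\zeta^L}^2],
\end{equation}
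where $y$ has weight $e^{-2\pi^2\beta\|y\|^2}$ on the dual lattice. The dual lattice is the orthogonal projection of $\Z^\Lambda$ onto $\ker\dd^*$. Since the box is contractible, $y\mapsto q=\dd y$ maps it bijectively onto the closed integer $3$-forms of the box. We have $\|q\|^2\le4d\|y\|^2$. By Lemma \ref{lem:gin} and \eqref{eq:gaussker}, the last expectation in \eqref{eq:poisson} can only increase if the weight is replaced by $\epsilon^{\|q\|^2}$, with $\epsilon=e^{-\pi^2\beta/(2d)}$.

For this local weight the argument leading to \eqref{eq:cluster} applies, with two $3$-cells adjacent when they are faces of a common $4$-cell. It bounds the expectation by $\sum_q\epsilon^{|q|_1}\ip q{\zeta^L}^2$, where the sum runs over connected closed forms. For small $\epsilon$ and fixed $L$, the forms that touch the boundary contribute $o(1)$ as the box grows. Any other $q$ is closed on $\Z^d$. Given indices $i,j,k$, choose a fourth index $l$; this is where $d\ge4$ is needed. Summing $x_l(\dd q)_{ijkl}(x)=0$ over $x$ gives $\sum_xq_{ijk}(x)=0$. Hence $|\ip q{\zeta^L}|\le C|q|_1^2L^{-d/2}$, and the sum is at most $\sum_{k\ge1}k^4(C\epsilon)^k\le C\epsilon$. Now let the box, and then $L$, tend to infinity in \eqref{eq:poisson}. The left-hand side tends to $\kappa\|\dd^*\zeta\|^2$, and both bounds follow.
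\end{proof}

\subsection{Wilson action}\label{sec:wilson}

\begin{proposition}
For the Wilson action, $\kappa(\beta)=0$ for small $\beta$, and $\kappa(\beta)\to\infty$ as $\beta\to\infty$.
\end{proposition}

\begin{proof}
The power series of $I_k$ gives $I_k(\beta)\le(\beta/2)^{|k|}I_0(\beta)$, so the first part of the previous proof applies.

For the second claim, by \eqref{eq:mono} and Proposition \ref{prop:villain} it suffices to show the following: given $\beta'$, we have $I_\cdot(\beta)\succeq\tilde w$ for all large $\beta$, where $\tilde w(j)=e^{-j^2/2\beta'}$. Put
\[
\epsilon(\beta)=\sup_{k\in\Z}\Big|\log\frac{I_k(\beta)^2}{I_{k-1}(\beta)I_{k+1}(\beta)}\Big|.
\]
For $k\ge1$ the ratio lies between $1$ and $1+1/k$, by the Tur\'an-type inequality of \cite{TN}. For fixed $k$ it tends to $1$, since $I_k(\beta)\sim e^\beta/\sqrt{2\pi\beta}$. Hence $\epsilon(\beta)\to0$ as $\beta\to\infty$.

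Let $u,v$ have the same parity, and put $j=(u-v)/2$. Summing second differences gives $|\log(I_{(u+v)/2}/\sqrt{I_uI_v})|\le\epsilon(\beta)j^2/2$. On each parity class, the matrix $I_{(u+v)/2}\,\tilde w(j)/\sqrt{I_uI_v}$ therefore differs from the Toeplitz matrix $\tilde w(j)$ by an operator of norm at most
\[
\sum_j\tilde w(j)\big(e^{\epsilon(\beta)j^2/2}-1\big),
\]
which tends to zero. The Toeplitz matrix is bounded below by the minimum of its symbol. This symbol is a periodised Gaussian, so its minimum is positive. The perturbed matrix is thus positive semidefinite for large $\beta$.
\end{proof}

For both actions it follows that $\beta_c=\inf\{\beta:\kappa(\beta)>0\}$ lies in $(0,\infty)$, as announced in the introduction.

\small
\normalsize

\appendix

\section{Construction of the state}\label{app:state}

\begin{proof}[Proof of Proposition \ref{prop:state}]
(b) As $V$ is real analytic, there is $\delta>0$ such that \eqref{eq:dual} extends to $|\operatorname{Im}f_p|\le\delta$, and $V(s)-\operatorname{Re}V(s-it)\le Ct^2$ for $|t|\le\delta$. Hence $\E_\Lambda[e^{\pm\ip nf}]\le e^{C\delta^2}$ for real $f$ with $\|f\|=\delta$. Homogeneity gives (b).

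\smallskip
(a) Removing a plaquette from $\Lambda$ replaces $w$ by $\mathbf 1_{\{0\}}$ there, and $w\succeq\mathbf 1_{\{0\}}$. By Lemma \ref{lem:gin}, $\E_\Lambda[e^{i\ip nf}]$ decreases with $\Lambda$. Together with the tightness given by (b), this shows that the law of $n$ has a limit which is independent of the exhaustion. The limit therefore has all the stated symmetries.

Let $G=e^{i\ip nf}$ with $f$ supported in $\Lambda$. For large $|x|$ the model on $\Lambda\cup(\Lambda+x)$ factorises, so monotonicity gives $\E[\overline G\,\tau_xG]\le(\E_\Lambda G)^2$. Thus $\limsup_{|x|\to\infty}\E[\overline G\,\tau_xG]\le(\E G)^2$. It follows that the average of $\tau_xG$ over any finite set of $x$ tends to $\E G$ in $L^2$ as the cardinality of the set grows. This forces $\tau_xG\to\E G$ weakly. Such $G$ span a dense subspace of $L^2$, so $n$ is mixing.

Let $G_f$ be the integrand on the right of \eqref{eq:dual}. Since no $w(k)$ vanishes, the translates of $e^{-V}$ span a dense subspace of the continuous functions on the circle. Hence the $G_f$ with $f$ supported in a given finite set span a dense subspace of the continuous functions of the corresponding variables $\dd\theta_p$. Also $G_fG_{f'}=G_{f+f'}$ when the supports are disjoint. So convergence, symmetry and mixing pass from $n$ to $\dd\theta$.

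\smallskip
(c) Take $\Lambda$ symmetric about the mirror. Write $n=n_++n_-+n_\parallel+n_\perp$, according to whether a plaquette has its centre on the positive side, has its centre on the negative side, is contained in the mirror, or is bisected by it. The reflection reverses the orientation of a bisected plaquette, so $\Theta n_\perp=n_\perp$. Put $n_-=\Theta n_+'$.

The constraint at an edge centred on the positive side involves only $(n_+,n_\perp)$, and its mirror image is the same constraint for $(n_+',n_\perp)$. The constraint at a bisected edge involves only $n_\perp$. At an edge contained in the mirror it reads $\dd^*n_+-\dd^*n_+'+\dd^*n_\parallel=0$. Represent these last constraints by an integral over angles $\theta_0$ on the edges in the mirror, and sum over $n_\parallel$. Writing $w(\cdot)$ for products of weights, we find that $\E_\Lambda[\overline{\Theta G}\,G]$ is a positive multiple of
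\[
\sum_{n_\perp}w(n_\perp)\int\prod_{p\text{ in the mirror}}e^{-V((\dd\theta_0)_p)}\,\Big|\sum_{n_+}w(n_+)G(n_+)e^{i\ip{\dd^*n_+}{\theta_0}}\Big|^2d\theta_0,
\]
where the sums respect the remaining constraints. This is nonnegative. Pass to the limit for bounded local $G$, and then to $L^2$.

\smallskip
(d) Existence, symmetry and convergence of $\PP^R$ follow from monotonicity, as in (a). A mirror $\{x_1=s\}$ with $s\in\Z+\frac12$ contains no edges. In finite volume its two sides are therefore conditionally independent given $n_\perp$. In a cylinder $n_\perp$ takes countably many values, so this independence passes to $\PP^R$. Since $\Theta$ fixes $n_\perp$, we get $\E^R[G\,|\,\mathcal F]=\E^R[G\,|\,n_\perp]=\E^R[\Theta G\,|\,n_\perp]$, and \eqref{eq:markov} follows.
\end{proof}

\section{Consequences of reflection positivity}\label{app:rp}

\subsection{A spectral condition}\label{app:cone}

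We use the standard Osterwalder--Schrader construction \cite[Section 6.1]{GJ}. Observables on the side $\{x_1>0\}$, with the form $(G,G')=\E[\overline{\Theta G}\,G']$, define a Hilbert space $\mathcal H$, and $(G,G)\le\|G\|_2^2$. Translation by $e_1$ acts as a self-adjoint contraction $T$. It is nonnegative, by positivity in the mirror $\{x_1=\frac12\}$. The translations by $e_j$, $j\ge2$, act as unitaries $U_j$, and all these operators commute.

\begin{lemma}\label{lem:cone}
Each point $(\lambda,e^{iq})$, $|q|\le\pi$, of the joint spectrum of $(T,U_j)$ satisfies $\lambda\le e^{-|q|/60}$. In particular $\|(I-U_j)T^\ell\|\le23/\ell$ for integers $\ell\ge1$.
\end{lemma}

\begin{proof}
Take $j=2$. The normal operator $Z=TU_2$ is translation by $e_1+e_2$, and $Z^*$ is translation by $e_1-e_2$. In the Hilbert space $\mathcal H'$ of the mirror $\{x_1+x_2=0\}$, the translations by $e_1$ and by $e_2$ are adjoint to each other. So translation by $e_1+e_2$ acts there as a nonnegative contraction $T'$.

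Let $G$ be bounded and local. Choose an integer $r$ such that $G$ and $\Theta G$ depend only on plaquettes centred in $\{|x_1+x_2|<2r\}$. For integers $a,a'\ge0$,
\[
(G,Z^{2r+a}Z^{*a'}G)=\big(G',\ T'^a\,\tau_{r(e_1+e_2)+a'(e_1-e_2)}G\big)_{\mathcal H'},
\]
where $G'$ is the image of $\tau_{-r(e_1+e_2)}\Theta G$ in the diagonal mirror. Hence, for every polynomial $\pi_0$,
\[
|(G,Z^{2r}\pi_0(Z)Z^{*a'}G)|\le\|G\|_2^2\sup_{[0,1]}|\pi_0|.
\]
Take $\pi_0(z)=(z^{4m}(1-z^m))^k$. Its supremum on $[0,1]$ is at most $4^{-k}$, and the absolute values of its coefficients add up to $2^k$. Expanding $Z^{*2r}\pi_0(Z^*)$ in powers of $Z^*$, we obtain for the spectral measure $\nu_G$ of $Z$
\[
\int|z|^{4r}\,|z^{4m}(1-z^m)|^{2k}\,\nu_G(dz)\le2^{-k}\|G\|_2^2.
\]
Let $k\to\infty$. As such $G$ are dense, $|z|^{8m}|1-z^m|^2\le\frac12$ on the spectrum of $Z$, for every $m\ge1$.

For $z=\lambda e^{iq}$ with $q\ne0$, choose $m=\lceil\pi/(2|q|)\rceil$. Then $\pi/2\le m|q|\le3\pi/2$, so $|1-z^m|\ge1$. Thus $\lambda\le2^{-1/(8m)}\le e^{-|q|/60}$. Finally, $|q|e^{-\ell|q|/60}\le60/(e\ell)\le23/\ell$.
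\end{proof}

By lattice symmetry, we have the following consequence. Let $s,a$ and $\ell\ge1$ be integers, let $G$ be on the side $\{x_i<s\}$, and let $G'$ be on the side $\{x_i>s+\ell\}$. Then, for $j\ne i$,
\begin{equation}\label{eq:slide}
|\E[G\,(\tau_{ae_j}G'-G')]|\le\frac{23|a|}\ell\,\|G\|_2\|G'\|_2.
\end{equation}

\subsection{Proof of Proposition \ref{prop:qv}}

With $D_k$ as in \eqref{eq:Dk} and $m\ge1$, define
\[
[\psi,\psi']=\frac1{mb}\sum_{k=0}^{m-1}D_k(\psi)D_k(\psi').
\]
Proposition \ref{prop:state}(b) gives $\|[\psi,\psi']\|_2\le K^2\|\psi\|\|\psi'\|$. For disjoint cubes one gains a power.

\begin{lemma}\label{lem:off}
Let $B,B'\subset\Z^{d-1}$ be disjoint cubes of side $s$, with $b\le s\le mb$, and let $\alpha,\alpha'\in\W_0$ be unit vectors. Then
\[
\big\|[\alpha\mathbf 1_B,\alpha'\mathbf 1_{B'}]\big\|_2\le Cs^{d-1}(b/s)^{1/6},
\]
where $C$ depends only on $d$ and $K$.
\end{lemma}

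\begin{proof}
The cubes are separated in some spatial direction. Put $\ell=\lceil b^{1/3}s^{2/3}\rceil$, and remove from $B'$ the $\ell+1$ layers nearest to $B$. This changes the bracket by at most $Cs^{d-1}\sqrt{\ell/s}$ in $L^2$, which is of the required order. Write $D_k,D_k'$ for the two resulting sequences, and put
\[
Q_a=\sum_{k=0}^{m-1}D_kD'_{k+a},\qquad S=mb\,s^{d-1}.
\]
Apply \eqref{eq:slide} to $G=D_kD_l$ and $G'=D_k'D_l'$, with a translation in time. Summing over $k,l$ gives
\[
|\E[Q_a^2]-\E[Q_0^2]|\le CS^2\,ab/\ell.
\]
On the other hand, $Q_0,\dots,Q_{m-1}$ are Fourier coefficients of $(\sum_{k=0}^{m-1}D_ke^{-ik\phi})(\sum_{k=0}^{2m-1}D_k'e^{ik\phi})$. Bessel's inequality and Proposition \ref{prop:state}(b) give $\sum_{a<m}\E[Q_a^2]\le CS^2$. Average over $0\le a<A$, where $A=\lceil(s/b)^{1/3}\rceil\le m$. This yields
\[
\E[Q_0^2]\le CS^2(Ab/\ell+1/A)\le CS^2(b/s)^{1/3}.\qedhere
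\]
\end{proof}

Let $b\le s\le s'\le mb$, with $b,s,s'$ dyadic. Split a cube $B$ of side $s'$ into cubes $B_i$ of side $s$ by repeated halving. Applying Lemma \ref{lem:off} to the cross terms at each step, and summing a geometric series, we get
\begin{equation}\label{eq:split}
\Big\|\frac{[\alpha\mathbf 1_B,\alpha\mathbf 1_B]}{|B|}-\frac1{|B|}\sum_i[\alpha\mathbf 1_{B_i},\alpha\mathbf 1_{B_i}]\Big\|_2\le C(b/s)^{1/6}.
\end{equation}
For a cube $B$ of side $s$, let $v_\alpha(b,s)=\E[D_0(\alpha\mathbf 1_B)^2]/(b|B|)$. Taking expectations in \eqref{eq:split} shows that $v_\alpha(b,s)$ converges as $s\to\infty$ through dyadic values. The limit is a quadratic form in $\alpha$. It is invariant under signed permutations of the spatial coordinates, since boundary layers of $B$ are negligible. It therefore has a constant value $\kappa_b$ on unit vectors, and
\begin{equation}\label{eq:rate}
|v_\alpha(b,s)-\kappa_b|\le C(b/s)^{1/6},
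\end{equation}
with $C$ independent of $b$.

Put $\zeta_t=\sum_{y\in B}\ip{n(t,y)}\alpha$. For $t\ge1$, positivity in the mirror $\{x_1=t/2\}$ gives $\E[\zeta_0\zeta_t]\le0$. Hence
\begin{equation}\label{eq:decr}
v_\alpha(b,s)=\frac1{|B|}\sum_{t\in\Z}\Big(1-\frac{|t|}b\Big)_+\E[\zeta_0\zeta_t]\quad\text{is nonincreasing in the integer }b,
\end{equation}
and so $\kappa_{2b}\le\kappa_b$.

Now let $g$ be a spatial step form on the grid $\eta\Z^d$, and take $s'=mb=\eta L$. Each time slab contributes to $\sum_kD_k[g]^2$ a translate of
\[
\eta^d\sum_{B,B'}|B|^{-1}[g_B\mathbf 1_B,g_{B'}\mathbf 1_{B'}],
\]
where the finite sum runs over cubes of side $s'$, and the $g_B\in\W_0$ are the values of $g$. The terms with $B\ne B'$ tend to zero by Lemma \ref{lem:off}. For $B=B'$, use \eqref{eq:split} with $s$ fixed. The second term there is an average of translates of one local observable, so by mixing it tends to $v_\alpha(b,s)$ in $L^2$. Letting $s\to\infty$ and using \eqref{eq:rate} completes the proof.\qed

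\subsection{Proof of Proposition \ref{prop:cov}}

We need a bounded version of the Malgrange--Zerner flat tube theorem, and we include its short proof.

\begin{lemma}\label{lem:tube}
Let $G$ be continuous on $\R^2$. Suppose that, whenever one variable is fixed and real, $G$ extends holomorphically in the other to $\{|\operatorname{Im}s|<\pi/2\}$, with modulus at most $A$. Then $G$ extends holomorphically to $\{|\operatorname{Im}s_1|+|\operatorname{Im}s_2|<\pi/2\}$, with modulus at most $A$.
\end{lemma}

\begin{proof}
Shifting one contour shows that the Fourier transform of $Ge^{-s_1^2-s_2^2}$ is at most $CAe^{-\frac\pi2\max(|\xi_1|,|\xi_2|)}$. Fourier inversion gives the extension, with a bound $C(s)A$ in which $C(s)$ does not depend on $G$. Apply this bound to $G^k$, take $k$th roots, and let $k\to\infty$.
\end{proof}

The forms $\E[n_L(f)n_L(f')]$ are bounded by $K^2$ on $\mathsf H$. Let $\mathcal Q$ be any pointwise limit along a sequence of dyadic $L$, extended sesquilinearly. Shifting the components of $f_L$ by a bounded number of lattice steps changes $f_L$ by $o(1)$ in $\ell^2$. Hence $\mathcal Q$ is invariant under translations and signed permutations. In particular it is given by a bounded Hermitian Fourier multiplier $h(\xi)$. Since $\dd^*n=0$, the form $\mathcal Q$ vanishes on exact forms, so
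\begin{equation}\label{eq:cons}
\iota_\xi h(\xi)=0\quad\text{for almost every }\xi.
\end{equation}
Proposition \ref{prop:state}(c) gives $-\mathcal Q(\vartheta f,f)\ge0$ for $f$ supported on one side of a mirror through the origin. We show in three steps that $h=\kappa P^\perp$. For the use of mirrors to obtain rotational invariance of scalar two-point functions, see \cite{Qiu}.

\medskip
\noindent\textbf{Step 1: $h$ has few angular modes.} Let $f,f'$ be supported in $\{x_1^2+x_2^2\le\delta^2/4\}$. Put $k(x)=\mathcal Q(f,\tau_xf')$ for $x$ in the $(1,2)$-plane, and $A=K^2\|f\|\|f'\|$. Let $\nu$ be one of the eight unit normals to mirrors in this plane. In the Hilbert space defined by $-\mathcal Q(\vartheta\,\cdot,\cdot)$, the translations in direction $\nu$ form a continuous semigroup of self-adjoint contractions. Hence, for $y\perp\nu$, the function $t\mapsto k(t\nu+y)$ extends holomorphically to $\{\operatorname{Re}t>\delta\}$, with modulus at most $A$.

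Apply Lemma \ref{lem:tube} in the variables $x_j=\delta+e^{s_j}$. It extends $k$, with the same bound, to the region
\[
\operatorname{Re}x_1>\delta,\quad\operatorname{Re}x_2>\delta,\quad|\operatorname{Im}x_1\operatorname{Im}x_2|<(\operatorname{Re}x_1-\delta)(\operatorname{Re}x_2-\delta).
\]
Take $x=r(\cos z,\sin z)$ with $z=\phi+i\gamma$ and $\pi/10\le\phi\le2\pi/5$. In the last inequality, the right side minus the left side is at least $r^2\sin\phi\cos\phi-\sqrt2\,\delta r\cosh\gamma$. So $x$ lies in the region whenever $e^{|\gamma|}<r/(5\delta)$.

The same argument applies in the frames rotated by multiples of $\pi/4$. The eight ranges of $\phi$ overlap and cover the circle, and the extensions agree because they agree for real $z$. Thus $z\mapsto k(r\cos z,r\sin z)$ is holomorphic, periodic and bounded by $A$ in the strip $|\operatorname{Im}z|<\log(r/5\delta)$. Its $m$th Fourier coefficient is therefore at most $A(5\delta/r)^{|m|}$.

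Now take $f=\varphi_\delta(x_1,x_2)\chi(x_3,\dots,x_d)\,\alpha$, and let $f'$ be the same with $\alpha'$ in place of $\alpha$. Here $\varphi_\delta$ is a radial approximate identity of width $\delta$ and $\chi\in L^2$, so that $A\le C\delta^{-2}$. As $\delta\to0$, the function $k$ converges as a distribution to a multiple of the Fourier transform of the bounded function
\[
\Phi(\xi_1,\xi_2)=\int|\hat\chi|^2\,\ip\alpha{h(\xi)\alpha'}\,d\xi_3\cdots d\xi_d.
\]
Projection onto an angular mode commutes with the Fourier transform. So for $|m|\ge3$, the $m$th angular mode of $\Phi$ has a Fourier transform supported at the origin. That mode is then a bounded polynomial, hence constant, hence zero. Since $\chi,\alpha,\alpha'$ are arbitrary, $h$ contains only the angular modes $|m|\le2$ in the $(1,2)$-plane.

\medskip
\noindent\textbf{Step 2: $h$ is rotation covariant.} Let $R_\phi$ be the rotation of the $(1,2)$-plane. On the complexification of $\W$ it has eigenvalues $1$ and $e^{\pm i\phi}$. The eigenspaces for the last two are
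\[
E_\mp=\{(e_1\mp ie_2)\wedge u:\ u\in\operatorname{span}(e_3,\dots,e_d)\}.
\]
For almost every $\xi$, the matrix $\Psi(\phi)=R_\phi^{-1}h(R_\phi\xi)R_\phi$ is a trigonometric polynomial of degree at most $4$, by Step 1. By lattice symmetry it has period $\pi/2$, so $\Psi=\Psi_0+\Psi_4e^{4i\phi}+\Psi_{-4}e^{-4i\phi}$.

The two extreme terms are excluded by conservation of flux. To reach frequency $\pm4$, each of the three factors must contribute its extreme frequency. Hence $\Psi_{\pm4}$ has its range in $E_\pm$. By \eqref{eq:cons}, also $\iota_\xi\Psi_{\pm4}=0$. But
\[
\iota_\xi\big((e_1\pm ie_2)\wedge u\big)=(\xi_1\pm i\xi_2)u-(\xi\cdot u)(e_1\pm ie_2),
\]
so $\iota_\xi$ is injective on $E_\pm$ when $(\xi_1,\xi_2)\ne0$. Therefore $\Psi$ is constant.

Rotations of coordinate planes and reflections generate $O(d)$. After averaging over $O(d)$, which changes $h$ only on a null set, $h$ is covariant at every point. By \eqref{eq:cons}, $h(\xi)$ is carried by $\ker\iota_\xi=\bigwedge^2\xi^\perp$. There it commutes with $O(\xi^\perp)$, and is thus scalar. Hence $h(\xi)=c(|\xi|)P^\perp(\xi)$ for a bounded measurable function $c$.

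\medskip
\noindent\textbf{Step 3: $c=\kappa$.} Let $\alpha=e_2\wedge e_3$, $f=\alpha\mathbf 1_{[0,t)\times[0,\ell)^{d-1}}$ and $\bar v(t,\ell)=\mathcal Q(f,f)/(t\ell^{d-1})$. For dyadic $\ell$, this is the limit of $v_\alpha(\lfloor tL\rfloor,\ell L)$ along our sequence. By \eqref{eq:rate}, $|\bar v(t,\ell)-\kappa|\le C(t/\ell)^{1/6}$ for dyadic $t\le\ell$. By \eqref{eq:decr}, $\bar v$ is monotone in $t$. Hence, for every $t>0$, $\bar v(t,\ell)\to\kappa$ as $\ell\to\infty$ through dyadic values.

In terms of the Fej\'er densities $\varrho_t(s)=(1-\cos ts)/(\pi ts^2)$,
\[
\bar v(t,\ell)=\int\varrho_t(\xi_1)\prod_{j\ge2}\varrho_\ell(\xi_j)\ c(|\xi|)\Big(1-\frac{\xi_2^2+\xi_3^2}{|\xi|^2}\Big)d\xi.
\]
As $\xi'\to0$, the integral over $\xi_1$ tends to $\int\varrho_t(s)c(|s|)\,ds$. To see this, discard $|\xi_1|<\epsilon$ and use $|\xi|$ as the variable on the rest. It follows that
\[
\int_0^\infty(1-\cos ts)\,\frac{c(s)-\kappa}{s^2}\,ds=0\qquad\text{for all }t\in\R.
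\]
Taking a second difference in $t$ shows that the integrable function $(1-\cos s)(c(s)-\kappa)/s^2$ has zero cosine transform. So $c=\kappa$ almost everywhere.

Thus all limit points coincide, and $\E[n_L(f)^2]\to\kappa\|P^\perp f\|^2$ for dyadic $L$. The scaling identity \eqref{eq:scale} and the compactness of $\{f^c:1\le c\le2\}$ remove the restriction on $L$.

\medskip
\noindent\textbf{Step 4: pointwise asymptotics.} Let $G\in\mathcal H$ be a single plaquette variable, and let $\nu$ be its joint spectral measure for $(T,U_2,\dots,U_d)$. For large $t$ put $s=\lfloor t/(120d)\rfloor$. The average of $\tau_xG$ over $x\in\{0,\dots,s-1\}^d$ has squared norm at most $K^2s^{-d}$. On the spectral set $\{\lambda\ge e^{-1/t}\}$, Lemma \ref{lem:cone} gives $|q_j|\le60/t$, so the multiplier of this average is within $\frac12$ of $1$. Hence $\nu(\lambda\ge e^{-1/t})\le Ct^{-d}$, a bound which is trivial for bounded $t$. Integrating it gives $\|T^tG\|_{\mathcal H}^2\le Ct^{-d}$.

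Let $\mathcal C(x)=\E[n_{ij}(0)n_{kl}(x)]$. By symmetry we may suppose that $x_1=\max_a|x_a|$. Then $\mathcal C(x)=\pm(G,T^{x_1-O(1)}U_2^{x_2}\cdots U_d^{x_d}G')$, where $G,G'$ are plaquette variables near the origin. Split the power of $T$ into three nearly equal parts. The bound just proved, Lemma \ref{lem:cone} and $\|(I-T)T^\ell\|\le1/\ell$ give
\[
|\mathcal C(x)|\le C|x|^{-d},\qquad|\mathcal C(x\pm e_a)-\mathcal C(x)|\le C|x|^{-d-1},\quad1\le a\le d.
\]
So every sequence $L\to\infty$ has a subsequence along which $L^d\mathcal C(\lfloor Lx\rfloor)$ converges, locally uniformly on $\R^d\setminus\{0\}$, to a continuous function. Testing against forms with disjoint compact supports identifies this function as the kernel of $\kappa P^\perp$, which is $-\kappa\mathcal M_{ij,kl}$. Since $\mathcal M$ is homogeneous of degree $-d$, the proof is complete.\qed

\end{document}
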